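\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Strong unique continuation in step two]{Strong unique continuation for all analytic Grushin and H\"ormander operators of step two}
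\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP=X_1^2+\dots+X_h^2+X_0+V$ have real analytic coefficients, and suppose that $X_1,\dots,X_h$ and their first commutators span the tangent space at a point. Solutions of $\cP u=0$ need not be analytic there. We prove that every nontrivial solution nevertheless has a finite vanishing order, and a nonzero homogeneous polynomial as its blow-up profile. Nothing is assumed on the rank of the vector fields, on the characteristic set or on symmetries. We deduce strong unique continuation, unique continuation from sets of positive measure, and the same properties for sums of eigenfunctions and for the heat semigroup at a fixed time.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a connected open set. We study the equation
\begin{equation}\label{eq:u}
 \cP u:=\sum_{j=1}^h X_j^2u+X_0u+Vu=0\qquad\text{in }\Omega,
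\end{equation}
where $X_0,\dots,X_h$ are real vector fields with real analytic coefficients and $V$ is a real analytic, possibly complex valued, function. We always assume that the Lie algebra generated by $X_1,\dots,X_h$ has rank $N$ at every point. Then distributional solutions are smooth by H\"ormander \cite{Hor}. By Bony \cite{Bony}, a solution which vanishes on a nonempty open set vanishes identically. Our subject is the strong form of Bony's theorem: can a nontrivial solution be \emph{flat} at a point, that is, have all its derivatives equal to zero there?

We say that $\cP$ has \emph{step two} at $\xi_0\in\Omega$ if
\begin{equation}\label{eq:step}
 \operatorname{span}\{X_i(\xi_0),\,[X_i,X_j](\xi_0):1\le i,j\le h\}=\R^N .
\end{equation}
The model example is the Grushin operator $\Delta_x+|x|^2\Delta_y$. Two other operators of Grushin type which satisfy \eqref{eq:step} everywhere are
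\begin{equation}\label{eq:examples}
 \partial_{x_1}^2+\partial_{x_2}^2+x_1^2\partial_y^2
 \qquad\text{and}\qquad
 \partial_x^2+(x^2+y^2)\partial_y^2 .
\end{equation}
Both have non-analytic solutions, see Baouendi and Goulaouic \cite{BaGo} and M\'etivier \cite{Me2}. Sub-Laplacians on analytic sub-Riemannian manifolds of step two are further examples. When $N\le h(h+1)/2$, condition \eqref{eq:step} holds at a given point for generic vector fields.

\subsection{Asymptotic behavior of solutions at a degenerate point}

For the operator $\Delta_x+|x|^{2\alpha}\Delta_y+V$, Abatangelo, Ferrero and Luzzini \cite{AFL} proved that a nontrivial solution is asymptotic, at each degenerate point, to a nonzero homogeneous solution of the unperturbed equation. Such profiles govern the behavior of eigenvalues under singular perturbations of the domain. Their proof rests on an Almgren monotonicity formula, and hence on the exact form of the principal part. We obtain the profile for every analytic principal part of step two.

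Choose affine coordinates $\xi=(\xi',\xi'')$ centered at the given point so that $X_1(0),\dots,X_h(0)$ span $\{\xi''=0\}$. Put $d_\rho(\xi',\xi'')=(\rho\xi',\rho^2\xi'')$ and define $\cP_\rho$ by $\cP_\rho(f\circ d_\rho)=\rho^2(\cP f)\circ d_\rho$. As $\rho\to0^+$, the coefficients of $\cP_\rho$ converge to those of a homogeneous operator $\widehat\cP$ with polynomial coefficients.

\begin{theorem}\label{t:main}
Let $\cP$ have step two at $0\in\Omega$ and let $u\not\equiv0$ solve \eqref{eq:u}. Then there exist an integer $\ell\ge0$ and a polynomial $\Psi\not\equiv0$, with $\Psi\circ d_\rho=\rho^\ell\Psi$ and $\widehat\cP\Psi=0$, such that
\[
 \rho^{-\ell}\,u\circ d_\rho\to\Psi\qquad\text{in }C^\infty_{\rm loc}(\R^N)\text{ as }\rho\to0^+ .
\]
\end{theorem}

The whole difficulty is to exclude flat solutions. Near a point of step two, solutions belong to the Gevrey class $G^2$, that is, $|\partial^\gamma u|\le C^{|\gamma|+1}(\gamma!)^2$; see Derridj and Zuily \cite{DZ} and Proposition \ref{p:gevrey}. This class contains many flat functions, but we show that none of them is a nontrivial solution.

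\begin{theorem}\label{t:gevrey}
Let $\cP$ have step two at $0$, and allow $X_0$ to have complex analytic coefficients. If $u\in G^2$ solves $\cP u=0$ near $0$ and is flat at $0$, then $u$ vanishes near $0$.
\end{theorem}

\begin{remark}
The exponent $2$ is optimal. For $0<s<1$ the function $\exp(-(x^2/2-iy)^{-s})$ belongs to $G^{1+1/s}$, is flat at the origin, and is annihilated by $\partial_x^2+x^2\partial_y^2-i\partial_y$. In particular, Theorem \ref{t:main} fails for complex $X_0$. It also fails for $V\in C^\infty$, already on the Heisenberg group, by the counterexamples of Bahouri \cite{Bah}.
\end{remark}

\subsection{Unique continuation principles}

We say that $u$ vanishes to infinite order at $\xi_0$ if $\int_{|\xi-\xi_0|<r}|u|^2=O(r^n)$ as $r\to0^+$ for every $n$. For a smooth function this is equivalent to flatness.

\begin{corollary}\label{c:1}
If a solution of \eqref{eq:u} vanishes to infinite order at a point where $\cP$ has step two, then it vanishes identically in $\Omega$.
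\end{corollary}

\begin{corollary}\label{c:2}
Suppose that $\cP$ has step two at one point at least. Then a solution of \eqref{eq:u} which vanishes on a set of positive measure vanishes identically. If $\cP$ has step two everywhere, the zero set of a nontrivial solution lies in a countable union of smooth hypersurfaces.
\end{corollary}

\begin{corollary}\label{c:3}
Corollaries \ref{c:1} and \ref{c:2} hold, more generally, for every $u\in L^2(\Omega)$ such that $\|\cP^ju\|_{L^2(\Omega)}\le C^{j+1}(2j)!$ for all $j$.
\end{corollary}

The last statement applies to finite sums of $L^2$ eigenfunctions. It also applies to $e^{t\cP}f$ with $t>0$ and $f\in L^2$, for any self-adjoint realization of $\cP$ which is bounded above.

Earlier positive results fall into three groups. The first concerns the Grushin operator itself: see Garofalo \cite{Ga}, Garofalo and Shen \cite{GS}, De Bie and Lian \cite{DL}, and \cite{AFL}. Garofalo and Vassilev \cite{GV} and Banerjee and Garofalo \cite{BG} allow variable coefficients, but only for operators built on the Grushin vector fields, which excludes both examples \eqref{eq:examples}. These works treat rough potentials, and several treat $\alpha\ne1$, so they are not contained in ours.

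In the second group the characteristic set is symplectic and solutions are analytic: see Treves \cite{Tr}, Tartakoff \cite{Ta} and M\'etivier \cite{Me1}. The third concerns Carnot groups, where Garofalo and Lanconelli \cite{GL} and Garofalo and Rotz \cite{GR} assume a bound on the so-called discrepancy of the solution. The unconditional question for groups is posed in \cite{GR}. Groups of step two are the simplest instance of \eqref{eq:step}. The point of Theorem \ref{t:main} is that no model structure is required: the rank of the vector fields may jump, the characteristic set may be singular, and the higher commutators are arbitrary.

Monotonicity formulas bound the vanishing order linearly in terms of the doubling index. For the first operator in \eqref{eq:examples} no polynomial bound holds (Subsection \ref{ss:example}), so we use a different method. We lift the equation to a free group of step two, and average a smoothed solution over the endpoints of horizontal polygons with sides of length $r$. By rotating each side with a suitable complex rotation, we bound these averages in the closed sector $|\arg r|\le\pi/4$. The lifted operator contains terms such as $x^4\partial_y^2$, which are not dominated by the group sub-Laplacian. For this reason the bound is proved one scale at a time, in a range of frequencies which depends on the scale.

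The bound is then used twice. It shows that, at low frequencies, a flat solution has size $\exp(-\rho^{-2-\sigma})$ at scale $\rho$, for some $\sigma>0$. It also shows that any such decay propagates to a fixed scale and forces $u=0$. The first step follows the idea of the relative Watson lemma of Malgrange and Ramis \cite{MR}. The idea of propagating only low frequency smallness comes from Laurent and L\'eautaud \cite{LL}. We also use the lifting method of Rothschild and Stein \cite{RS} and Goodman \cite{Go}, and Gaveau's approach to the heat kernel \cite{Gav}.

Section \ref{s:setting} fixes the setting and Section \ref{s:means} proves the estimate in the sector. Section \ref{s:propagation} contains the proofs of the theorems and corollaries. The regularity results needed there are independent of the main argument and are collected in Section \ref{s:regularity}. The Appendix contains the lifting and the example just mentioned.

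\section{Functional setting}\label{s:setting}

Adding a zero vector field if necessary, we assume $h\ge2$. Let $k=h(h-1)/2$ and $[x,x']=(x_ix_j'-x_jx_i')_{i<j}$. The free group of step two is $\G=\R^h\times\R^k$ with the product
\[
 (x,y)(x',y')=\big(x+x',\,y+y'+\tfrac12[x,x']\big).
\]
For $z=(x,y)$ we put $\delta_\rho z=(\rho x,\rho^2y)$ and $\|z\|=(|x|^2+|y|)^{1/2}$. We write $B_\rho=\{\|z\|<\rho\}$, while $|z|$ is the Euclidean norm. All scalar products on $\C^h$ and $\C^k$ are \emph{bilinear}. The skew-symmetric matrix $J_\tau$, $\tau\in\C^k$, is defined by $\langle J_\tau x,x'\rangle=\tau\cdot[x,x']$. We set
\[
 Y_j=\partial_{x_j}+\tfrac12[x,e_j]\cdot\nabla_y,\qquad L=\sum_{j=1}^hY_j^2 .
\]
We denote by $D_1,\dots,D_{h+k}$ the right invariant fields $\partial_{x_j}-\frac12[x,e_j]\cdot\nabla_y$ and $\partial_{y_i}$, and by $D^I$ a product of $|I|$ of them. They are divergence free and commute with $L$.

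The semigroup $e^{sL}$ preserves the Schwartz class, and $e^{sL}f(z)=\E_zf(Z_s)$, where
\[
 Z_s=(\mathsf B_s,\,y+\cA_s(\mathsf B)),\qquad \cA_s(\gamma)=\frac12\int_0^s[\gamma,d\gamma],
\]
and $\mathsf B$ is the Brownian motion generated by $\Delta_x$ and started at $x$. A random variable $F$ in the Wiener chaoses of order at most $j$ satisfies (see \cite[Chapter 5]{Ja})
\begin{equation}\label{eq:chaos}
 \|F\|_{L^p}\le p^{j/2}\|F\|_{L^2},\qquad p\ge2 .
\end{equation}
In particular, the stochastic area of a Brownian motion or bridge has a finite exponential moment.

Our smoothing operators are
\[
 G_{a,b}=e^{aL+b\Delta_y},\qquad a,b>0 .
\]
They form a two-parameter Markov semigroup, and $(G_{\theta^2a,\theta^4b}f)\circ\delta_\theta=G_{a,b}(f\circ\delta_\theta)$. Suppose that $z$ stays in a bounded set, that $|f|\le1$, and that $f=0$ in a ball of fixed radius around $z$. Then Brownian scaling and the exponential moments give
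\begin{equation}\label{eq:tail}
 |G_{a,b}f(z)|\le Ce^{-c/s}\qquad\text{for }a,b\le s\le1 .
\end{equation}

Between two fixed concentric balls there are, for every $m$, Ehrenpreis cutoffs with $|\partial^\gamma\chi|\le(Cm)^{|\gamma|}$ for $|\gamma|\le m$ \cite[Theorem 1.4.2]{Hor2}. We call them cutoffs of order $m$. Bounds of this form are stable under products and analytic changes of variables.

The following lifting is proved in the Appendix.

\begin{proposition}\label{p:lift}
Let $\cP$ be as in Theorem \ref{t:gevrey}. Near $0\in\G$ there exist an analytic submersion $\Pi$ into $\R^N$ with $\Pi(0)=0$, and an operator $P$ with analytic coefficients, such that $P(f\circ\Pi)=(\cP f)\circ\Pi$. The rescaled operator, defined by $P_\rho(f\circ\delta_\rho)=\rho^2(Pf)\circ\delta_\rho$, has the Taylor expansion
\[
 P_\rho=L+\sum_{j\ge1}E_j,\qquad E_j=\sum_{|\nu|=j-1,\ |I|\le2}e_{I,\nu}(\rho)\,z^\nu D^I,
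\]
where, for $0<\rho\le1$ and $n\ge1/\rho$,
\begin{equation}\label{eq:coeff}
 \sum_{|\nu|=j-1,\ |I|\le2}n^{|I|-2}|e_{I,\nu}(\rho)|\le(C\rho^{1/4})^j .
\end{equation}
As $\rho\to0^+$, the coefficients of $P_\rho$ converge, locally uniformly in $\C^{h+k}$, to those of $L$ plus a constant vector field.
\end{proposition}

Until the proof of Theorem \ref{t:gevrey} is complete, $u$ is as in that theorem. We fix $v\in C_c^\infty(\G)$ which equals a nonzero multiple of $u\circ\Pi$ near $0$ and satisfies $|\partial^\gamma v|\le1$ for $|\gamma|\le2$. We write $v_\rho=v\circ\delta_\rho$. The positive constants $c,C$ may change from line to line. They depend only on $\cP$ and $v$.

\section{Spherical means in a complex sector}\label{s:means}

Let $q=4h$, and let $d\omega$ be the normalized surface measure on $\mathbb S=(\mathbb S^{h-1})^q\subset\R^{hq}$. The endpoint of the horizontal polygon with sides $\omega_1,\dots,\omega_q$ is
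\[
 \Gamma(\omega)=(\omega_1,0)\cdots(\omega_q,0)=\Big(\sum_i\omega_i,\ \frac12\sum_{i<j}[\omega_i,\omega_j]\Big).
\]
For a monomial $p(\omega)=\omega^\alpha$ we define
\[
 \cM_p[U](r)=\int_{\mathbb S}p(\omega)\,U(\delta_r\Gamma(\omega))\,d\omega .
\]
If $U$ is entire, so is $\cM_p[U]$. The aim of this section is the following estimate in the sector
\[
 \Sigma=\{r\in\C:|r|\le4,\ |\arg r|\le\pi/4\}.
\]

\begin{proposition}\label{p:sector}
There is a constant $C_*$ with the following property. Let $\Lambda\ge C_*$, $\rho\le\Lambda^{-C_*}$, $n\ge1/\rho$ and
\[
 (\Lambda n)^{-1}\le b\le a\le n^{-1}.
\]
Then, for every monomial $p$ of degree $d\le\Lambda^3n$ and every $r\in\Sigma$,
\begin{equation}\label{eq:sector}
 |\cM_p[G_{a,b}v_\rho](r)|\le\Lambda^{Cd}e^{Cn}\Big(\sup_{z\in\G}e^{-cn\|z\|^2}|v_\rho(z)|+e^{-c\Lambda^2n}\Big).
\end{equation}
\end{proposition}

The function $G_{a,b}v_\rho$ may contain frequencies of size $\Lambda n$, and yet the loss is only $e^{Cn}$. It will be essential that $\Lambda$ can be a negative power of $\rho$.

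\subsection{Heat kernels with polynomial insertions}

For $\tau\in\C^k$ put $H=iJ_\tau$, so that $H^T=-H$. The matrix $H_0=iJ_{\Re\tau}$ is Hermitian. Let $|\Im\tau|\le\tau_0$, with $\tau_0>0$ so small that $\|H-H_0\|\le1/4$. The boundary $\mathcal C$ of the $\frac12$-neighborhood of the spectrum of $H_0$ has length at most $\pi h$, and on $\mathcal C$ the resolvents of $H$ and $H_0$ are bounded by $4$. Hence, for $f$ holomorphic near the strip $|\Im\lambda|\le1/2$,
\begin{equation}\label{eq:calculus}
 \|f(H)\|\le C\max_{\mathcal C}|f|,\qquad
 \|f(H)-f(H_0)\|\le C\tau_0\sup_{|\Im\lambda|\le1/2}|f'(\lambda)| .
\end{equation}
The second bound follows from
\[
 f(H)-f(H_0)=\frac1{(2\pi i)^2}\oint_{\mathcal C}\oint_{\mathcal C}\frac{f(\lambda)-f(\lambda')}{\lambda-\lambda'}(\lambda-H)^{-1}(H-H_0)(\lambda'-H_0)^{-1}d\lambda\,d\lambda' .
\]
In particular the symmetric matrix $A=H\coth H$ satisfies, after decreasing $\tau_0$,
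\begin{equation}\label{eq:A}
 \|A-A_0\|\le\tfrac12,\qquad\text{where $A_0=H_0\coth H_0$ is real and $A_0\ge I$.}
\end{equation}

Let $\Phi$ be a polynomial on $\G^m$, $m\ge0$, and let $|\Phi|_1$ be the sum of the moduli of its coefficients. Given $0\le s_1\le\dots\le s_m\le T$, set
\[
 \cW_\Phi f(z)=\E_z\big[\Phi(Z_{s_1},\dots,Z_{s_m})f(Z_T)\big].
\]

\begin{lemma}\label{l:kernel}
If $\tau_0$ is small enough, then for $b,T>0$ the operator $e^{b\Delta_y}\cW_\Phi$ has the entire kernel
\begin{equation}\label{eq:kernel}
 K_\Phi(z,z')=c_hT^{-h/2-k}\int_{\R^k+i\eta}\exp\Big(-\frac{b\,\tau\cdot\tau}{T^2}-\frac{\cE}{T}\Big)\,\Theta(\tau,x,z')\,d\tau ,
\end{equation}
where $\eta\in\R^k$ is any vector with $|\eta|\le\tau_0$, and
\begin{equation}\label{eq:phase}
 \cE=\tfrac14\langle Ax,x\rangle-\tfrac12\langle(A+H)x,x'\rangle+\tfrac14\langle Ax',x'\rangle+i\tau\cdot(y'-y).
\end{equation}
The amplitude $\Theta$ is holomorphic in $\tau$ and polynomial in $(x,z')$. If $\deg\Phi\le l$, then for complex $x,z'$
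\begin{equation}\label{eq:amplitude}
 |\Theta|\le C^{l+1}|\Phi|_1\big((1+|\tau|)^2(1+|x|+|z'|)^2+Tl\big)^l .
\end{equation}
\end{lemma}

\begin{proof}
For a path $\gamma$ on $[0,1]$, let $\Phi[\gamma]$ be the value of $\Phi$ at the points
\[
 \big(\gamma(s_j/T),\ y'+\cA_{s_j/T}(\gamma)-\cA_1(\gamma)\big),\qquad j=1,\dots,m .
\]
Let $z,z'$ be real, let $\gamma_*$ be the segment from $x$ to $x'$, and let $\beta$ be the Brownian bridge from $0$ to $0$ on $[0,1]$. In the convolution $e^{b\Delta_y}$ we take as integration variable the vertical component $y'$ of $Z_T$. We condition on $\mathsf B_T=x'$ and write the Gaussian kernel as a Fourier integral in the frequency $\tau/T$. This gives
\begin{gather*}
 K_\Phi=c_hT^{-h/2-k}\int_{\R^k}e^{-b|\tau|^2/T^2+i\tau\cdot(y-y')/T}\,\mathcal I\,d\tau,\\
 \mathcal I=e^{-|x-x'|^2/4T}\,\E\big[e^{i\tau\cdot\cA_1(\gamma_*+\sqrt T\beta)/T}\,\Phi[\gamma_*+\sqrt T\beta]\big].
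\end{gather*}
Put $S(\gamma)=\frac14\int_0^1\langle\dot\gamma,\dot\gamma\rangle-\frac12\int_0^1\langle H\gamma,\dot\gamma\rangle$. By the Cameron--Martin formula, for every smooth real path $\gamma$ from $x$ to $x'$,
\[
 \mathcal I=e^{-S(\gamma)/T}\,\E\big[e^{-S'(\gamma)\beta/\sqrt T+i\tau\cdot\cA_1(\beta)}\,\Phi[\gamma+\sqrt T\beta]\big].
\]
The right-hand side is entire in $\gamma-\gamma_*$ on finite dimensional subspaces. So the identity also holds for complex paths.

We choose the critical path, which solves $\ddot\gamma=2H\dot\gamma$:
\[
 \dot\gamma(s)=\frac{2He^{2sH}}{e^{2H}-1}(x'-x).
\]
Then $S'(\gamma)\beta=0$. Moreover $\dot\gamma(0)=(A-H)(x'-x)$ and $\dot\gamma(1)=(A+H)(x'-x)$. An integration by parts gives $S(\gamma)=\frac14\langle\dot\gamma,\gamma\rangle\big|_0^1$, which is the sum of the first three terms in \eqref{eq:phase}. We obtain \eqref{eq:kernel} for $\eta=0$, with
\[
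 \Theta=\E\big[e^{i\tau\cdot\cA_1(\beta)}\Phi[\gamma+\sqrt T\beta]\big].
\]

Now let $|\Im\tau|\le\tau_0$ and let $x,z'$ be complex. By \eqref{eq:calculus},
\[
 \|\gamma\|_{C^1}\le CM,\qquad M:=(1+|\tau|)(1+|x|+|z'|).
\]
By \eqref{eq:chaos}, each coordinate of the points at which $\Phi$ is evaluated has $L^{2l}$ norm at most $C(M^2+M\sqrt{Tl}+Tl)$. Also $\E e^{2\tau_0|\cA_1(\beta)|}\le C$ for small $\tau_0$. H\"older's inequality gives \eqref{eq:amplitude} and the holomorphy in $\tau$. Since $\cE$ grows at most linearly in $\tau$, the Gaussian factor shows that $K_\Phi$ is entire and allows the shift of contour.
\end{proof}

\subsection{Complex rotations}

\begin{lemma}\label{l:rotation}
Let $n\ge\Lambda\ge2$, $(\Lambda n)^{-1}\le b\le T\le2/n$ and $0\le d,l\le\Lambda^3n$. If $\deg p=d$, $\deg\Phi\le l$ and $|I|\le2l$, then for $r\in\Sigma$ and $z'\in\G$
\[
 \big|\cM_p[D^I_{z'}K_\Phi(\cdot,z')](r)\big|\le|\Phi|_1\,n^{C+|I|}\Lambda^{C(1+d)}(\Lambda+|z'|)^{Cl}\exp\frac{C-c\|z'\|^2}{T}.
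\]
\end{lemma}

\begin{proof}
We insert $z=\delta_r\Gamma(\omega)$ in \eqref{eq:kernel} and integrate first in $\omega$. The phase becomes
\begin{align*}
 \cE={}&\frac{r^2}4\sum_i\langle A\omega_i,\omega_i\rangle+\frac{r^2}2\sum_{i<j}\langle\omega_i,(A+H)\omega_j\rangle\\
 &-\frac r2\sum_i\langle(A+H)\omega_i,x'\rangle+\frac14\langle Ax',x'\rangle+i\tau\cdot y' .
\end{align*}
If $F$ is entire on $\C^h$ and $\Xi$ is a complex skew-symmetric matrix, then $F(\omega)$ and $F(e^\Xi\omega)$ have the same mean over $\mathbb S^{h-1}$. Indeed, the second mean is entire in $\Xi$ and constant for real $\Xi$. For fixed $\tau$ we may therefore replace each $\omega_j$ by the $j$-th power of a rotation:
\[
 \omega_j\mapsto R^j\omega_j,\qquad R=e^{-\operatorname{arsinh}H}=\sqrt{I+H^2}-H .
\]
We have $R^T=R^{-1}$, and $R$ commutes with $A$ and $H$. So the first sum in $\cE$ is unchanged. In the second sum $A+H$ is replaced by $(A+H)R^{j-i}$, and in the third by $(A+H)R^i$.

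For each $j\ge1$, the function
\[
 (\lambda\coth\lambda+\lambda)\big(\sqrt{1+\lambda^2}-\lambda\big)^j
\]
is bounded on the strip $|\Im\lambda|\le1/2$. Indeed, it is $O(\lambda^{1-j})$ as $\Re\lambda\to+\infty$, and it is exponentially small as $\Re\lambda\to-\infty$. By \eqref{eq:calculus}, all the new matrices are bounded \emph{uniformly in $\tau$}.

Take $\eta=-\tau_0y'/|y'|$, or $\eta=0$ if $y'=0$. Since $\Re r^2\ge0$, \eqref{eq:A} shows that after the substitution
\[
 \Re\cE\ge-C-C|x'|+\tfrac18|x'|^2+\tau_0|y'|\ge c\|z'\|^2-C .
\]
Keeping $\eta$ fixed, let us move $z'$ by a complex vector of length at most $\Lambda^{-1}(1+|z'|)^{-1}$. This changes $\cE$ by at most $C+C|\tau|/\Lambda$. Since $(2\Lambda)^{-1}\le b/T\le1$, we have
\[
 \Re\frac{b\,\tau\cdot\tau}{T}\ge\frac{|\Re\tau|^2}{2\Lambda}-C .
\]
Half of this quadratic term absorbs the change in $\cE$. The exponential in \eqref{eq:kernel} is thus bounded by
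\[
 \exp\Big(\frac{C-c\|z'\|^2}{T}-\frac{n|\Re\tau|^2}{8\Lambda}\Big).
\]

Next, $\|R\|\le C(1+|\tau|)$. After the substitution, therefore, $|p|\le(C(1+|\tau|))^{qd}$ and $|x|\le C(1+|\tau|)^q$. We use \eqref{eq:amplitude} with $Tl\le2\Lambda^3$, and the elementary bound
\[
 \int_{\R^k}(1+|\tau|)^je^{-n|\tau|^2/8\Lambda}d\tau\le\Lambda^{C(1+j)}\qquad\text{for }j\le C\Lambda^3n .
\]
This proves the asserted bound with $I$ empty, on the whole complex neighborhood of $z'$ just described.

Finally, $D^I$ is a mixed derivative with respect to $|I|$ successive left translations. Cauchy's inequalities with radii $c\,|I|^{-1}\Lambda^{-1}(1+|z'|)^{-2}$ cost a factor at most $n^{|I|}(\Lambda+|z'|)^{Cl}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sector}}

Put $\eps=C\rho^{1/4}$, as in \eqref{eq:coeff}. By taking $C_*$ large we make $\eps$ smaller than any prescribed power of $1/\Lambda$, and we ensure that $P_\rho v_\rho=0$ in $B_{2\Lambda}$. Note also that $\Lambda\le n$.

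Let $w=\chi v_\rho$, where $\chi$ is the dilate of a fixed cutoff, equal to $1$ in $B_\Lambda$ and supported in $B_{2\Lambda}$. By Lemma \ref{l:rotation} with $l=0$ and $T=a$, the contribution of $v_\rho-w$ to \eqref{eq:sector} is at most $\Lambda^{Cd}e^{Cn-c\Lambda^2n}$. It remains to treat $w$.

Define operators on the Schwartz class by
\[
 W_s^0=e^{sL},\qquad W_s^l=\sum_{j=1}^l\int_0^sW_{s'}^{l-j}E_j\,e^{(s-s')L}ds' .
\]
Then $\partial_sW_s^l=W_s^lL+\sum_{j=1}^lW_s^{l-j}E_j$. We sum over $l\le l_0:=\lceil\Lambda^2n\rceil$ and integrate in $s$, to obtain
\begin{equation}\label{eq:duhamel}
 w=\sum_{l\le l_0}W^l_{1/n}w-\sum_{l\le l_0}\int_0^{1/n}W_s^lf_l\,ds,\qquad f_l=P_\rho w-\sum_{j>l_0-l}E_jw .
\end{equation}
By \eqref{eq:coeff}, $|E_jw|\le n^2(\eps\Lambda^C)^j$. Since $P_\rho w=0$ in $B_\Lambda$,
\begin{equation}\label{eq:fl}
 |f_l|\le n^C\big(\mathbf 1_{\{\|z\|\ge\Lambda\}}+e^{-(l_0-l)}\big).
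\end{equation}

We claim that for $f\in C_c^\infty(\overline{B_{2\Lambda}})$, $0\le s\le1/n$, $l\le l_0$ and $r\in\Sigma$,
\begin{equation}\label{eq:W}
 |\cM_p[G_{a,b}W_s^lf](r)|\le\Lambda^{Cd}e^{Cn-l}\int_\G\exp\Big(\frac{C-c\|z'\|^2}{a+s}\Big)|f(z')|\,dz' .
\end{equation}
The operator $e^{aL}W_s^l$ is a sum, over the at most $2^l$ decompositions $l=j_1+\dots+j_m$, of integrals over $0<s_1<\dots<s_m<s$ of
\[
 e^{(a+s_1)L}E_{j_1}e^{(s_2-s_1)L}\cdots E_{j_m}e^{(s-s_m)L}.
\]
Select a term $z^{\nu_i}D^{I_i}$ from each $E_{j_i}$, and move all the fields $D_j$ to the right. They commute with the semigroup. Acting on a polynomial of degree at most $l$, a field $D_j$ does not raise the degree and multiplies $|\cdot|_1$ by at most $Cl$. So the product equals $\sum_I\cW_{\Phi_I}D^I$, with $T=a+s$, $|I|\le2l$, $\deg\Phi_I\le l$ and
\[
 \sum_In^{|I|}|\Phi_I|_1\le(n+Cl)^{|I_1|+\dots+|I_m|}\le\Lambda^{Cl}n^{|I_1|+\dots+|I_m|}.
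\]
We integrate $D^I$ by parts and apply Lemma \ref{l:rotation}. By \eqref{eq:coeff}, the sum over the selected terms contributes $\eps^ln^{2m}$, and the simplex has volume at most $n^{-m}/m!$. Since $n^m/m!\le e^n$ and $(2\eps\Lambda^C)^l\le e^{-l}$, the claim follows.

We now apply $G_{a,b}$ to \eqref{eq:duhamel}. The resulting identity extends to complex points, because all the kernels are entire with locally uniform bounds. In the first sum $1/n\le a+s\le2/n$, so \eqref{eq:W} gives the first term in \eqref{eq:sector}. In the second sum $(\Lambda n)^{-1}\le a+s\le2/n$. By \eqref{eq:fl} and \eqref{eq:W}, its contribution is at most
\[
 \Lambda^{Cd}e^{Cn}\big(e^{-c\Lambda^2n}+e^{C\Lambda n-l_0}\big)\le\Lambda^{Cd}e^{Cn-c\Lambda^2n}. \qed
\]

\section{The propagation of smallness}\label{s:propagation}

We first show that small spherical means give smallness at low frequencies on a whole ball.

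\begin{lemma}\label{l:moments}
There exist $C_1,c_1>0$, depending only on $h$, with the following property. Let $\mu\ge C_1$ and let $U$ be continuous on $\G$, with $|U|\le1$. Suppose that $|\cM_p[U](1)|\le e^{-C_1\mu}$ for all monomials of degree at most $C_1\mu$. Then
\[
 |G_{a,b}U|\le e^{-c_1\mu}\quad\text{in }B_{c_1},\qquad\text{for all }a,b\in[1/(2\mu),1/\mu].
\]
\end{lemma}

\begin{proof}
Let $\omega^0=(e_1,e_1,-e_1,-e_1,\dots,e_h,e_h,-e_h,-e_h)$, so that $\Gamma(\omega^0)=0$. We check that $\Gamma|_{\mathbb S}$ is a submersion at $\omega^0$. Moving $\omega_i$ in a direction $\xi\perp\omega_i$ produces the vector $(\xi,[m_i,\xi])$, where $m_i$ is the midpoint of the $i$-th side of the projected polygon. If $(\lambda,\tau)$ annihilates all these vectors, then $\lambda+J_\tau m_i$ is parallel to $\omega_i^0$ for every $i$. Comparing two consecutive sides equal to $e_j$, we see that $J_\tau e_j$ is parallel to $e_j$. By skew-symmetry $J_\tau e_j=0$ for all $j$, so $\tau=0$. Then $\lambda$ is parallel to both $e_1$ and $e_2$, and so $\lambda=0$.

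Near $\omega^0$ we thus have analytic coordinates $(z,t)$ on $\mathbb S$ with $\Gamma=z$ and $d\omega=\mathcal J(z,t)\,dz\,dt$. Let $K$ be the kernel of $G_{a,b}$ and let $|z_0|\le1$. By Lemma \ref{l:kernel}, $|K(z_0,z)|\le e^{C\mu}$ for complex $z$ with $|z|\le2$. Take cutoffs $\chi(z)$ and $\tilde\chi(t)$ of order $m=\lceil\mu\rceil+hq+1$, supported in the chart, with $\chi=1$ near $0$ and $\int\tilde\chi=1$. The function $\phi=K(z_0,z)\chi(z)\tilde\chi(t)/\mathcal J$ satisfies, by \eqref{eq:tail},
\[
 \int_{\mathbb S}\phi\;U\circ\Gamma\,d\omega=G_{a,b}(\chi U)(z_0)=G_{a,b}U(z_0)+O(e^{-c\mu})
\]
for $z_0$ in a fixed small ball.

With a further cutoff in the normal variables, we extend $\phi$ to a function on $\R^{hq}$ supported in a fixed ball, with $|\partial^\gamma\phi|\le e^{C\mu}(C\mu)^{|\gamma|}$ for $|\gamma|\le m$. Then $\|\hat\phi\|_{L^1}\le e^{C\mu}$. For a large constant $C'$ we also have $\int_{|\lambda|\ge C'\mu}|\hat\phi|\le e^{-\mu}$. For $|\lambda|\le C'\mu$, expanding the exponential in its Taylor series gives
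\[
 \Big|\int_{\mathbb S}e^{i\lambda\cdot\omega}\,U\circ\Gamma\,d\omega\Big|\le e^{C\mu-C_1\mu}+\sum_{j>C_1\mu}\frac{(C\mu)^j}{j!}\le2e^{eC\mu-C_1\mu},
\]
with $C$ independent of $C_1$. The lemma follows by Fourier inversion, once $C_1$ is large.
\end{proof}

\begin{definition}
We say that $v$ is \emph{$\mu$-small at scale $\rho$} if $|G_{1/\mu,1/\mu}v_\rho|\le e^{-c_1\mu}$ in $B_{c_1}$.
\end{definition}

\subsection{From small scales to large scales}

\begin{lemma}\label{l:up}
For every $\eps\in(0,1)$ there exist $\theta\in(0,1)$ and $\rho_\eps>0$ such that the following holds whenever $\rho\le\rho_\eps$ and $\theta^{2+\eps}\mu\ge1/\rho$. If $v$ is $\mu$-small at scale $\theta\rho$, then it is $\theta^{2+\eps}\mu$-small at scale $\rho$.
\end{lemma}

\begin{proof}
Put $n=\theta^{2+\eps}\mu$, $\Lambda=\theta^{-6-\eps}$, $a=\theta^2/\mu$, $b=\theta^4/\mu$ and $U=G_{a,b}v_\rho$. Then $U\circ\delta_\theta=G_{1/\mu,1/\mu}v_{\theta\rho}$. So, for every monomial $p$,
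\[
 |\cM_p[U](r)|\le e^{-c_1\mu}\qquad\text{for }0\le r\le c\theta .
\]
Proposition \ref{p:sector} applies if $\theta$ is small and $\rho_\eps\le\Lambda^{-C_*}$. For $\deg p\le C_1n$ it gives
\[
 |\cM_p[U]|\le\exp(Cn\log(1/\theta))\qquad\text{in }\Sigma,
\]
with $C$ independent of $\theta$.

The map $r\mapsto(r^4-(c\theta)^4)^{1/2}$ sends the interior of $\Sigma\setminus[0,c\theta]$ conformally onto a subdomain of the right half-plane containing the half-disc of radius $15$. It sends the slit to a boundary segment of length $2c^2\theta^2$. Hence the harmonic measure of the slit at $r=1$ is at least $c\theta^2$. By the two-constants theorem,
\[
 |\cM_p[U](1)|\le\exp\big(Cn\log(1/\theta)-c\theta^{-\eps}n\big)\le e^{-C_1n}
\]
if $\theta$ is small enough. Since $G_{1/n,1/n}v_\rho=G_{1/n-a,1/n-b}U$, Lemma \ref{l:moments} concludes the proof.
\end{proof}

\subsection{The decay of flat solutions}

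Gevrey regularity gives flat solutions the decay $e^{-c/\rho^2}$ at scale $\rho$ (Proposition \ref{p:aniso}). This just fails to be enough for Lemma \ref{l:up}, and we now improve the exponent. For a monomial $p$ of degree $d$ we put
\[
 F(r)=r^d\cM_p[v](r),\qquad r>0 .
\]

\begin{lemma}\label{l:approx}
There exist $\sigma,c_2>0$ such that, for all small $\rho$ and all $d\le\rho^{-2-\sigma}$, there is an entire function $F_\rho$ with
\[
 |F_\rho|\le e^{-c_2\rho^{-2}}\ \text{ in }\rho\Sigma,\qquad |F_\rho-F|\le e^{-\rho^{-2-\sigma}}\ \text{ in }(0,4\rho].
\]
\end{lemma}

\begin{proof}
Let $\kappa,\sigma>0$ be small constants, and put
\[
 n=\kappa\rho^{-2},\quad\Lambda=\rho^{-7\sigma},\quad m=\lceil n\Lambda^{1/6}\rceil,\quad s_0=(\Lambda n)^{-1},\quad s_1=(\Lambda^{2/3}n)^{-1}.
\]
For small $\rho$ we have $m\ge\rho^{-2-\sigma}$. Let $B$ be a Euclidean ball centered at $0$ which contains $\delta_r\Gamma(\mathbb S)$ for $0\le r\le4$. Let $\chi$ be a cutoff of order $2m$ which equals $1$ on $2B$. Write $\mathcal L=L+\Delta_y$, so that $G_{s,s}=e^{s\mathcal L}$. By \eqref{eq:aniso} below,
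\[
 \|\mathcal L^m(\chi v_\rho)\|_\infty\le(Cm\Lambda^{1/6})^{2m+C}.
\]
For $s\le s_1$, the remainder of order $m$ in the Taylor expansion of $e^{s\mathcal L}(\chi v_\rho)$ at $s=0$ is therefore at most $(Cs_1m\Lambda^{1/3})^m\le(C\Lambda^{-1/6})^m$. By \eqref{eq:tail}, $|e^{s\mathcal L}((1-\chi)v_\rho)|\le Ce^{-c/s_1}$ in $B$. So for each $z\in B$ there is a polynomial $Q_z$ of degree less than $m$ such that
\[
 Q_z(0)=v_\rho(z),\qquad|G_{s,s}v_\rho(z)-Q_z(s)|\le e^{-2m}\quad\text{for }0<s\le s_1 .
\]

By Chebyshev's inequality, every polynomial $Q$ of degree less than $m$ satisfies
\[
 |Q(0)|\le e^{Cm\sqrt{s_0/s_1}}\max_{[s_0,s_1]}|Q|\le e^{Cn}\max_{[s_0,s_1]}|Q| .
\]
By the Hahn--Banach theorem there is a measure $\varsigma$ on $[s_0,s_1]$, of total variation at most $e^{Cn}$, with $\int Q\,d\varsigma=Q(0)$ for all such $Q$. We define
\[
 F_\rho(r)=r^d\int\cM_p[G_{s,s}v_\rho](r/\rho)\,d\varsigma(s).
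\]
Then $|F_\rho-F|\le e^{Cn-2m}\le e^{-m}$ in $(0,4\rho]$.

For small $\sigma$, Proposition \ref{p:sector} applies with $a=b=s$, and the factor $r^d$ absorbs $\Lambda^{Cd}$. By \eqref{eq:flat} below,
\[
 \sup_ze^{-cn\|z\|^2}|v_\rho(z)|\le C\sup_{t>0}e^{-cnt-c/(\rho^2t)}\le Ce^{-c\sqrt\kappa\,\rho^{-2}}.
\]
Hence $|F_\rho|\le C\exp((C\kappa-c\sqrt\kappa)\rho^{-2})$ in $\rho\Sigma$. It suffices to choose $\kappa$ small.
\end{proof}

\begin{lemma}\label{l:decay}
For all small $\rho$, the function $v$ is $\rho^{-2-\sigma/4}$-small at scale $\rho$.
\end{lemma}

\begin{proof}
Put $\rho_j=2^{-j}\sqrt2\,\rho$, $F_j=F_{\rho_j}$, and let $d\le\rho_0^{-2-\sigma}$. We use the variable $\zeta=r^{-2}$, in which $\Sigma$ opens up to a half-plane. Let
\[
 M=\rho_0^{-\sigma/3},\qquad\vartheta=\frac{c_2}{8M},\qquad
 S_j=\Big\{|\arg\zeta|\le\frac\pi2-\vartheta,\ \rho_j^{-2}\le|\zeta|\le\rho_{j+1}^{-2}\Big\}.
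\]
For $\iota>0$ we consider on $S_j$ the holomorphic function
\[
 g_j(\zeta)=F_j(\zeta^{-1/2})\exp\big(M\zeta-\iota\,\zeta^{1+\vartheta/2}\big).
\]
Note that $(1+\vartheta/2)(\pi/2-\vartheta)<\pi/2$. We estimate $g_j$ on the boundary of $S_j$, uniformly in $\iota$.

On the two straight sides $M\Re\zeta\le c_2|\zeta|/8$ and $|F_j|\le e^{-c_2|\zeta|/4}$. Hence $|g_j|\le e^{-c_2|\zeta|/8}$ there. On the innermost arc, $|g_0|\le\exp(M\rho_0^{-2})$.

Consider next the arc common to $S_j$ and $S_{j+1}$. The function $F_j-F_{j+1}$ is bounded by $2$ in $\rho_{j+1}\Sigma$, and by $2\exp(-\rho_j^{-2-\sigma})$ on the real part of this sector. In either half of the sector, the harmonic measure of the real side is at least $c\vartheta$ at the points with $|r|=\rho_{j+1}$ and $|\arg r|\le\pi/4-\vartheta/2$. Since $\vartheta\rho_j^{-\sigma}\ge cM^2$, the two-constants theorem gives on this arc
\[
 |g_j-g_{j+1}|\le2\exp\big(-c\vartheta\rho_j^{-2-\sigma}+4M\rho_j^{-2}\big)\le\exp(-\rho_j^{-2}).
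\]

Let $\zeta_0=2\rho_0^{-2}=\rho^{-2}$, which is an interior point of $S_0$. Cauchy's formula gives
\[
 g_0(\zeta_0)=\frac1{2\pi i}\sum_{j=0}^J\int_{\partial S_j}\frac{g_j(\zeta)}{\zeta-\zeta_0}\,d\zeta ,
\]
and $|\zeta-\zeta_0|\ge c|\zeta|$ on all the contours. On the interior arcs only the differences $g_j-g_{j+1}$ appear. The integral over the outermost arc tends to zero as $J\to\infty$, because $\iota>0$. We conclude that $|g_0(\zeta_0)|\le C\exp(M\rho_0^{-2})$.

Letting $\iota\to0$, we obtain $|F_0(\rho)|\le C\exp(-M\rho_0^{-2})$. By Lemma \ref{l:approx},
\[
 |\cM_p[v_\rho](1)|=\rho^{-d}|F(\rho)|\le C\rho^{-d}\exp(-c\rho^{-2-\sigma/3}).
\]
For $\mu=\rho^{-2-\sigma/4}$, $d\le C_1\mu$ and small $\rho$, this is at most $e^{-C_1\mu}$. Now apply Lemma \ref{l:moments}.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:gevrey}}

We may assume $\sigma<1$. Take $\theta$ and $\rho_\eps$ from Lemma \ref{l:up} with $\eps=\sigma/8$, and fix a small $\rho\le\rho_\eps$. For every $j$, Lemma \ref{l:decay} shows that $v$ is $(\theta^j\rho)^{-2-2\eps}$-small at scale $\theta^j\rho$. We apply Lemma \ref{l:up} $j$ times. At each intermediate scale $\rho'$ the exponent is at least $(\rho')^{-2}$, so the hypothesis of that lemma holds. We find that $v$ is $\mu_j$-small at scale $\rho$, where
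\[
 \mu_j=\rho^{-2-2\eps}\theta^{-j\eps}\to\infty .
\]
Since $G_{1/\mu_j,1/\mu_j}v_\rho\to v_\rho$ pointwise, $v_\rho=0$ in $B_{c_1}$. As $\Pi$ is open, $u$ vanishes near $0$. \qed

\subsection{Proof of Theorem \ref{t:main} and of Corollary \ref{c:1}}

Corollary \ref{c:1} follows from Proposition \ref{p:gevrey}, Theorem \ref{t:gevrey} and Bony's theorem. Hence, in Theorem \ref{t:main}, the Taylor series of $u$ at $0$ is not zero. Let $\Psi$ be its nonzero $d_\rho$-homogeneous component of lowest degree $\ell$. The convergence follows from Taylor's formula. Letting $\rho\to0^+$ in $\cP_\rho(\rho^{-\ell}u\circ d_\rho)=0$, we get $\widehat\cP\Psi=0$. \qed

\subsection{Proof of Corollary \ref{c:2}}

By analyticity, \eqref{eq:step} holds outside a set of measure zero. A smooth function is flat at almost every point of its zero set. So the first statement follows from Corollary \ref{c:1}. Next, at a zero of finite order, the real or imaginary part of some derivative $\partial^\gamma u$ vanishes and has nonzero gradient. This gives the second statement. \qed

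\subsection{Proof of Corollary \ref{c:3}}

For small $|s|$, the series
\[
 U(s,\cdot)=\sum_{j\ge0}\frac{(-1)^js^{2j}}{(2j)!}\,\cP^ju
\]
converges in $L^2(\Omega)$ and solves $(\partial_s^2+\cP)U=0$. Hence $U$ and $u=U(0,\cdot)$ are smooth. If $\cP$ has step two at $\xi_0$, then $\partial_s^2+\cP$ has step two at $(0,\xi_0)$. If $u$ is flat at $\xi_0$, then so is every $\cP^ju$, and $U$ is flat at $(0,\xi_0)$. Corollary \ref{c:1} gives $U\equiv0$. The remaining statements follow as in the previous subsection. \qed

\section{Regularity results}\label{s:regularity}

The first result is due to Derridj and Zuily \cite{DZ}. In step two it has a short proof, which we include.

\begin{proposition}\label{p:gevrey}
If $X_0$ is real and $\cP$ has step two at $0$, then every solution of \eqref{eq:u} belongs to $G^2$ near $0$.
\end{proposition}

\begin{proof}
Let $0\le\chi\le1$ be a cutoff, equal to $1$ near $0$ and supported in a small ball. With $L^2$ norms over this ball, put
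\[
 a_j=\max_{|\gamma|=j}\frac{\|\chi^{2j}\partial^\gamma u\|}{(j!)^2},\qquad
 b_j=\max_{|\gamma|=j,\ 1\le i\le h}\frac{\|\chi^{2j+1}\partial^\gamma X_iu\|}{j!\,(j+1)!}.
\]
For a large constant $C_0$, let $\bar a_j=\sum_{i\le j}C_0^{j-i}a_i$, define $\bar b_j$ likewise, and set $s_j=\bar a_j+\bar b_j$. For $|\gamma|=j$, Leibniz's rule and the analyticity of the coefficients give
\begin{gather*}
 \|\chi^{2j}[\partial^\gamma,X_i]u\|+\|\chi^{2j}\partial^\gamma(Vu)\|\le Cj!\,(j+1)!\,\bar a_j\qquad(0\le i\le h),\\
 \|\chi^{2j+1}[\partial^\gamma,X_i]X_iu\|\le C((j+1)!)^2\,\bar b_j\qquad(1\le i\le h).
\end{gather*}
We pair $\partial^\gamma\cP u=0$ with $\chi^{4j+2}\partial^\gamma\bar u$, integrate by parts once, and take real parts. The leading term coming from $X_0$ is $\frac12\int\chi^{4j+2}X_0|\partial^\gamma u|^2$, and we integrate it by parts as well. The result is
\[
 b_j^2\le C\bar a_js_j .
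\]
By \eqref{eq:step}, each $\partial_l$ is a combination with smooth coefficients of the $X_i$ and $X_iX_{i'}$, $i,i'\ge1$. For $f=\partial^\gamma u$, one integration by parts gives
\[
 \|\chi^{2j+2}\partial_lf\|^2\le C\sum_{i,i'\ge1}\|\chi^{2j+1}X_{i'}f\|\big(\|\chi^{2j+3}X_i\partial_lf\|+(j+1)\|\chi^{2j+2}\partial_lf\|\big).
\]
Hence $a_{j+1}^2\le Cs_js_{j+1}$. Together, the two inequalities give $s_{j+1}\le Cs_j^{1/4}s_{j+1}^{3/4}$. So $s_j\le C^{j+1}$, and Sobolev's embedding concludes the proof.
\end{proof}

We now return to the function $v$ of Section \ref{s:setting}. It belongs to $G^2$ near $0$, and it is flat at $0$.

\begin{proposition}\label{p:aniso}
Let $B\subset\G$ be a fixed Euclidean ball centered at $0$. For small $\rho$ and every integer $m\ge\rho^{-2}$,
\begin{equation}\label{eq:aniso}
 \sup_B|\partial^\gamma v_\rho|\le(C\rho^2m^2)^{|\gamma|+C}\qquad\text{for }|\gamma|\le m .
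\end{equation}
Moreover,
\begin{equation}\label{eq:flat}
 |v(z)|\le Ce^{-c/\|z\|^2}\qquad\text{for all }z\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $m'=2(m+h+k)$ and $K=(\rho m')^2\ge m'$. Let $\Omega_j$, $0\le j\le m'$, be the ball concentric with $B$ whose radius is larger by $1-j/m'$. We claim that, for suitable constants $C_2,C_3,C_4\ge1$,
\begin{equation}\label{eq:induction}
 \|\partial_x^\alpha\partial_y^\beta v_\rho\|_{L^2(\Omega_j)}\le C_2C_3^{|\alpha|}(C_4K)^{|\alpha|+|\beta|},\qquad j=2|\alpha|+|\beta|\le m' .
\end{equation}
For $|\alpha|\le1$, the Gevrey estimates bound the left-hand side by $C^{|\beta|+1}\rho^{2|\beta|}(|\beta|!)^2$, which suffices.

For $|\alpha|\ge2$ we argue by induction on $j$. Write $\partial_x^\alpha\partial_y^\beta=\partial_x^{\alpha''}\partial^\gamma$ with $|\alpha''|=2$, and put $w=\partial^\gamma v_\rho$. For small $\rho$, the operator $P_\rho+\Delta_y$ is uniformly elliptic in $\Omega_0$, with uniformly analytic coefficients. Therefore
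\[
 \|\partial_x^{\alpha''}w\|_{L^2(\Omega_j)}\le C\big\|\,|[P_\rho,\partial^\gamma]v_\rho|+|\Delta_yw|+m'^2|w|\,\big\|_{L^2(\Omega_{j-1})}.
\]
All the derivatives on the right have index at most $j-1$. By induction, the last two terms contribute at most $CC_3^{-2}$ times the right-hand side of \eqref{eq:induction}. In the commutator, the terms where $i\ge1$ derivatives fall on a coefficient carry a total factor at most $(Cm')^i$. They involve derivatives of total order at most $|\alpha|+|\beta|-i$, and of order at most $|\alpha|$ in $x$. So the commutator contributes at most $C\sum_{i\ge1}(C/C_4)^i$ times that right-hand side. For large $C_3$ and $C_4$ this proves \eqref{eq:induction}. Sobolev's embedding then gives \eqref{eq:aniso}.

Finally, take $m=\lceil\rho^{-2}\rceil$. Since $v_\rho$ is flat at $0$, Taylor's formula and \eqref{eq:aniso} give
\[
 |v_\rho(z)|\le(Cm)^{m+C}\frac{(C|z|)^m}{m!}\le e^{-m}\qquad\text{for }|z|\le c .
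\]
This is \eqref{eq:flat}.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{p:lift}}

Let
\[
 \Pi(x,y)=\exp\Big(\sum_ix_iX_i+\sum_{i<j}y_{ij}[X_i,X_j]\Big)(0).
\]
This map is analytic near $0$, and it is a submersion by \eqref{eq:step}. Give the variables $x$ weight $1$ and the variables $y$ weight $2$. Write $O_m$ for an analytic function whose Taylor series contains only monomials of weight at least $m$. For analytic $f$, with all the derivatives of $f$ evaluated at $0$,
\[
 f\circ\Pi=f(0)+\sum_ix_iX_if+\frac12\sum_{i,j}x_ix_jX_iX_jf+\sum_{i<j}y_{ij}[X_i,X_j]f+O_3 .
\]
Consequently
\[
 Y_j(f\circ\Pi)=X_jf+\sum_ix_iX_iX_jf+O_2=(X_jf)\circ\Pi+O_2 .
\]
Let $S$ be an analytic right inverse of $d\Pi$, and put
\[
 Y_j'=S\big(X_j\circ\Pi-d\Pi\,Y_j\big),\qquad Y_0'=S(X_0\circ\Pi).
\]
For $j\ge1$ the coefficients of $Y_j'$ are $O_2$. The operator
\[
 P=\sum_{j=1}^h(Y_j+Y_j')^2+Y_0'+V\circ\Pi
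\]
satisfies $P(f\circ\Pi)=(\cP f)\circ\Pi$.

Expand $P-L$ in the terms $z^\nu D^I$, with $I$ ordered and $|I|\le2$. The coefficients are bounded by $C^{|\nu|+1}$. Each term is $\delta_\rho$-homogeneous of some degree $e\ge|\nu|-4$, and in $P_\rho$ it is multiplied by $\rho^{e+2}$. The fields $Y_j$ have degree $-1$, and for $j\ge1$ the fields $Y_j'$ contain only terms of degree at least $0$. Hence $e\ge-1$ for all the terms, except for a constant vertical vector field coming from $Y_0'$, which has degree $-2$. This gives the convergence of the coefficients.

The exceptional term has $|I|=1$ and $\nu=0$, so $n^{|I|-2}\le\rho$. For the other terms, $e+2\ge\max(1,|\nu|-2)\ge(|\nu|+1)/4$. This proves \eqref{eq:coeff}. \qed

\subsection{The vanishing order is not polynomial in the doubling index}\label{ss:example}

Write
\[
 g_n(s):=e^{-s^2}\tanh^{2n}(s/8)=\int_\R\hat g_n(\lambda)e^{i\lambda s}d\lambda .
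\]
Since $|\tanh(s/8)|\le1$ for $|\Im s|\le2\pi$, we have $|\hat g_n(\lambda)|\le Ce^{-2\pi|\lambda|}$ uniformly in $n$. The functions
\[
 u_n(x_1,x_2,y)=\int_\R\hat g_n(\lambda)\exp\big(\lambda x_2-\lambda^2(x_1^2/2-iy)\big)\,d\lambda
\]
are therefore uniformly bounded in $\{|x_2|<6\}$. They are annihilated there by $\partial_{x_1}^2+\partial_{x_2}^2+x_1^2\partial_y^2$. The moments of $\hat g_n$ of order less than $2n$ vanish, so $u_n$ vanishes to order at least $n$ at the origin. On the other hand, $\tanh^{2n}(s/8)\ge c$ for $s\ge4\log n$, and so
\[
 u_n(1,0,0)=\frac1{\sqrt{2\pi}}\int_\R g_n(s)e^{-s^2/2}ds\ge e^{-C\log^2n}\qquad\text{for large }n.
\]
Thus the doubling index $\log\big(\sup_{|\xi|<4}|u_n|/\sup_{|\xi|<2}|u_n|\big)$ is $O(\log^2n)$, while the vanishing order is at least $n$.

\end{document}
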